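\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\del}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\hk}{\hat\kappa}
\allowdisplaybreaks

\begin{document}

\title[Analytic and $H^2$ sharp fronts for singular SQG]{Lifespan of Analytic Sharp Fronts and Existence of $H^2$ Sharp Fronts for Singular SQG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed sharp fronts for the generalised SQG equation with velocity $|\nabla|^{-2+\beta}\nabla^\perp\theta$, in the whole singular range $1<\beta<2$. We show that an analytic front stays analytic for as long as its arc-chord constant and the $L^2$ norm of its curvature stay bounded, and that these quantities give a lower bound for its lifespan. We also construct solutions from arbitrary simple $H^2$ curves, and prove well-posedness in $H^r$ for $r>\frac94-\frac14(2-\beta)^2$. Earlier results required $H^3$ for closed curves and $H^{(3+\beta)/2}$ for graphs. The main tool is a quartic correction to the bending energy.
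\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a scalar $\theta(x,t)$ on the plane that is transported according to
\[ \theta_t+(|\nabla|^{-2+\beta}\nabla^\perp\theta)\cdot\nabla\theta=0 . \]
This family contains the Euler equation ($\beta=0$) and the Surface Quasi-Geostrophic (SQG) equation ($\beta=1$). Throughout, we fix $\beta\in(1,2)$, so that the velocity is rougher than $\theta$. A sharp front is a solution for which $\theta$ is the indicator function of a moving domain. Up to a constant factor in the time variable, its boundary $z(\cdot,t):\T=\R/2\pi\Z\to\R^2\simeq\mathbb C$ obeys the contour dynamics equation
\begin{equation}\label{CDE}
z_t=\zeta+\lambda z_s,\qquad \zeta(s)=-\int_\T\frac{z_s(s+h)-z_s(s)}{|z(s+h)-z(s)|^\beta}\,dh .
\end{equation}
The real function $\lambda$ does not affect the shape of the curve, and is chosen to keep $|z_s|$ independent of $s$.

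Accordingly, we call $z\in H^2(\T;\mathbb C)$ a \emph{front} if it is injective and $|z_s|$ is a positive constant $L$. We write $z_s=Le^{i\phi}$ and $\kappa=\phi_s$, so that the curvature is $\kappa/L$, and we set
\[
\Gamma(z)=\sup_{s\in\T,\ 0<|h|\le\pi}\frac{L|h|}{|z(s+h)-z(s)|},\qquad \M(z)=\|\kappa\|_{L^2}+\Gamma(z).
\]
The number $\M(z)$ is finite for every front and is invariant under dilations.

Local existence for SQG fronts goes back to Rodrigo \cite{Rod} for smooth graphs, and to Gancedo \cite{Gan} for closed curves in $H^3$. For $0<\beta\le1$ the theory has since reached $H^2$, through the work of Gancedo and Patel \cite{GP}, Gancedo, Nguyen and Patel \cite{GNP}, and Chen and Sun \cite{CS}. Less is known for $1<\beta<2$. Closed fronts were constructed in $H^4$ by Chae, Constantin, C\'ordoba, Gancedo and Wu \cite{CCCGW}, and in $H^3$ in \cite{GP}; the latter is the best result listed in the recent table \cite[Table 1]{CS}. The paper \cite{GP} also gives a continuation criterion, in terms of a time integral involving the arc-chord constant and $\|z_{ss}\|_{L^q}$ with $q>2/(2-\beta)$. For graphs over the line, Ai and Avadanei \cite{AA} proved well-posedness at the regularity $H^r$, $r\ge(3+\beta)/2$. For long time results near a line or a circle see \cite{CGI,BCGS}, and for self-similar fronts see \cite{GSP}.

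Our starting point is the theorem of Khor and Rodrigo \cite{KR}, which extends work of Fefferman and Rodrigo \cite{FR} on SQG: an analytic simple closed curve launches an analytic solution of \eqref{CDE} for a short time. The proof is of Cauchy--Kowalevski type. The time it provides depends on the strip of analyticity of the data, and it leaves open whether analyticity can be lost while the curve is still regular. We prove that $\M$ alone decides how long the analytic solution lasts. Below, $L_0=|\del_sz_0|$.

\begin{thm}\label{thm-analytic}
For each $M>0$ there is $\tau_0=\tau_0(\beta,M)>0$ with the following property. Let $z_0$ be an analytic front with $\M(z_0)<M$. Then \eqref{CDE} has a unique smooth solution with data $z_0$ on a maximal interval $[0,T^*)$, and:
\begin{enumerate}
\item[(i)] $T^*>\tau_0L_0^\beta$;
\item[(ii)] for each $T<T^*$ there is $\rho>0$ such that the curves $z(\cdot,t)$, $0\le t\le T$, have uniformly bounded holomorphic extensions to $|\operatorname{Im}s|<\rho$;
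\item[(iii)] if $T^*<\infty$, then $\M(z(\cdot,t))\to\infty$ as $t\uparrow T^*$.
\end{enumerate}
Parts \textup{(i)} and \textup{(iii)} hold for all smooth fronts.
\end{thm}

Since the lifespan in (i) involves no higher norm, it survives passage to rough data.

\begin{thm}\label{thm-rough}
Let $r\ge2$, let $z_0\in H^r$ be a front with $\M(z_0)<M$, and let $T=\tau_0L_0^\beta$. Then \eqref{CDE} has a solution $z\in C([0,T];H^r)$ with data $z_0$. If
\[ r>r_\beta:=\frac94-\frac{(2-\beta)^2}4, \]
then this is the only solution in $L^\infty(0,T;H^r)$, and it depends continuously in $C([0,T];H^r)$ on the front $z_0\in H^r$.
\end{thm}

For closed curves, the regularity needed for existence thus drops from $H^3$ to $H^2$, and that needed for well-posedness drops below $H^{9/4}$. Both thresholds are also lower than the one known for graphs, because $2<r_\beta=\frac{3+\beta}2-\frac{(\beta-1)^2}4$. In (iii), the exponent $q>2/(2-\beta)$ of \cite{GP}, which tends to infinity as $\beta\to2$, is replaced by $2$, although our condition is not a time-integrated one. We do not prove uniqueness for $2\le r\le r_\beta$.

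The proof uses the tangent angle and the length as unknowns, as in Hou, Lowengrub and Shelley \cite{HLS}. The leading term is then a dispersive operator with constant coefficients; this structure was used in \cite{FR,KR}, and for $\beta<1$ by Kiselev and Luo \cite{KL}. The only dangerous part of the derivative of $\|\kappa\|_{L^2}^2$ is a quartic form. Its symbol vanishes at every resonance by parity, so we can remove it by correcting the energy. Corrections of this kind come from \cite{CKSTT,KTa,HITW}, and normal forms were applied to sharp fronts in \cite{AA,BCGS}. What is specific to our argument is that the symmetrised symbol is divided by the full four-wave resonance function, with bounds that close at the level of $H^2$. For analyticity we adapt the method of \cite{LO,KV}. For uniqueness we use Strichartz estimates on short time intervals \cite{BGT,KTz}.

Section \ref{sec-prelim} fixes notation and recalls the smooth theory. Section \ref{sec-rewrite} derives and expands the equation for the tangent angle. The quartic symbol is studied in Section \ref{sec-symbol}, and the main a priori estimate is proved in Section \ref{sec-energy}. Sections \ref{sec-analytic} and \ref{sec-unique} treat analyticity and uniqueness, and Section \ref{sec-proofs} completes the proofs of both theorems.

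\section{Preliminaries}\label{sec-prelim}

Fourier coefficients and $L^q$ norms on $\T$ are taken with respect to $ds/2\pi$. We write $\br\xi=(1+\xi^2)^{1/2}$ and $D=-i\del_s$. A simple closed curve has $\hk(0)=\pm1$. Also, $1/\Gamma(z)$ is the minimum of $|\int_0^1e^{i\phi(s+ah)}da|$ over $s\in\T$ and $|h|\le\pi$, so that
\begin{equation}\label{gamma-cts}
|\Gamma(z)^{-1}-\Gamma(\tilde z)^{-1}|\le\|\phi-\tilde\phi\|_{L^\infty}.
\end{equation}
Since $\beta<2$, the integral $\zeta$ converges absolutely in $L^2$ for every front, and $z\mapsto\zeta$ is continuous from $H^2$ to $L^2$.

\begin{defn}[Solutions]
A solution on $[0,T]$ is a function $z\in L^\infty(0,T;H^2)\cap W^{1,\infty}(0,T;L^2)$ such that every $z(\cdot,t)$ is a front, and \eqref{CDE} holds for almost every $t$ with a real $\lambda$ of mean zero. It is smooth if $z\in C^1([0,T];H^n)$ for all $n$.
\end{defn}

A solution is continuous into $C^1$, so $L$, $1/L$ and $\Gamma$ are bounded on $[0,T]$.

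\begin{rem}
In \cite{GP,KR}, $\lambda$ is instead required to vanish at one point. The substitution $s\mapsto s+\ell(t)$ changes $\lambda$ into $\lambda(s+\ell(t),t)+\ell'(t)$, so the two conventions are equivalent for smooth solutions.
\end{rem}

The following consequence of \cite[Theorems 4 and 5]{GP} is the only result on \eqref{CDE} that we quote.

\begin{thm}[Smooth solutions, \cite{GP}]\label{thm-GP}
Every smooth front is the initial value of a smooth solution on an interval $[0,T^*)$ such that, if $T^*<\infty$, then $\|z\|_{H^3}+\Gamma(z)/L$ is unbounded on $[0,T^*)$.
\end{thm}

\begin{lem}[Approximation]\label{lem-dense}
Every front in $H^r$, $r\ge2$, is a limit in $H^r$ of smooth fronts.
\end{lem}
\begin{proof}
As $e^{i\phi}$ takes two $\R$-independent values, there are smooth real $f_1,f_2$ for which the numbers $\int f_je^{i\phi}ds$ are $\R$-independent. Let $\phi_n$ be mollifications of $\phi$. The implicit function theorem gives real $a_n,b_n\to0$ with $\int e^{i(\phi_n+a_nf_1+b_nf_2)}ds=0$. These corrected angles define smooth closed curves, which are simple for large $n$ by the argument for \eqref{gamma-cts}.
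\end{proof}

\begin{defn}[Weights]
A \emph{weight} is an even smooth function $w$ on $\R$, nondecreasing on $[0,\infty)$, with $w(0)=1$ and $|w^{(j)}(\xi)|\le C_w\br\xi^{-j}w(\xi)$ for $j=1,2,3$. We put $\|f\|_w=\|w\hat f\|_{\ell^2}$.
\end{defn}

The main examples are $\br\xi^{r-2}$, $r\ge2$. Every front has $\|\kappa\|_w\ge1$, and every weight satisfies
\begin{equation}\label{subadd}
w(\xi_1+\dots+\xi_n)\le n^{C_w}\max_jw(\xi_j).
\end{equation}
Implicit constants may depend on $\beta$, on $C_w$, and on the bound $M$ in force.

\begin{lem}[A bounded kernel]\label{lem-kernel}
With $N=\max(\br\xi,\br{\xi'})$, let
\[ k(\xi,\xi')=N^{1-\beta}\br{\xi+\xi'}^{\beta-2}+\br{\xi+\xi'}^{\beta-3}. \]
Then $k\gtrsim1/N$, and $k$ is the kernel of a bounded operator on $\ell^2(\Z)$.
\end{lem}
\begin{proof}
The lower bound follows from $\br{\xi+\xi'}\le2N$. The second summand is handled by Young's inequality. For the first we use Schur's test with the function $\br\xi^{-1/2}$. The ranges $|\xi'|\le|\xi|/2$, $|\xi|/2<|\xi'|<2|\xi|$ and $|\xi'|\ge2|\xi|$ contribute at most constant multiples of
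\[ \br\xi^{-1}\br\xi^{1/2},\qquad \br\xi^{1-\beta}\br\xi^{\beta-1}\br\xi^{-1/2},\qquad\sum_{|\xi'|\ge2|\xi|}\br{\xi'}^{-3/2}, \]
respectively. Each of these is $O(\br\xi^{-1/2})$.
\end{proof}

\section{Rewriting the equation with the tangent angle}\label{sec-rewrite}

\subsection{Evolution of $\phi$ and $L$}

Fix an even smooth $\chi$, supported in $[-3\pi/2,3\pi/2]$, with $\sum_j\chi(h+2\pi j)=1$. In particular $\chi=1$ near $0$. Define the odd measure
\[ d\nu(h)=\frac{\beta\chi(h)}{h|h|^\beta}\,dh. \]
For $|h|\le3\pi/2$ and $a\in[0,1]$, suppressing $s$ and $h$ from the notation, let
\[ \Phi(a)=\phi(s+ah)-\phi(s),\qquad A=\int_0^1e^{i\Phi(a)}da,\qquad G=\frac{\operatorname{Re}A}{|A|^{\beta+2}}. \]
Then $z(s+h)-z(s)=hz_s(s)A$, and so $(3\Gamma)^{-1}\le|A|\le1$. With all integrals over $h\in\R$, we set
\begin{align*}
S&=\int(G\cos\Phi(1)-1)\,d\nu, & \mu&=\int\big(\chi|A|^{-\beta}-1\big)\frac{dh}{|h|^\beta},\\
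R&=\int(\Phi(1)-G\sin\Phi(1))\,d\nu+\mathcal T\kappa, & \mathcal T\kappa&=\int\big((1-\chi)\kappa(s+h)-\chi'\Phi(1)\big)\frac{dh}{|h|^\beta}.
\end{align*}
Near $h=0$, the expressions in parentheses in $S$, $R$ and $\mu$ are $O(\sup_a|\Phi(a)|^2)$. This is $O(h^2)$ in $L^1$ and $O(|h|)$ in $L^\infty$. Hence $S,R\in L^1$ and $\mu\in L^\infty$, and they depend continuously on the front $z\in H^2$. The operator $\mathcal T$ is a Fourier multiplier with symbol $O(\br\xi^{-1})$. Finally, let
\[ a_\beta=\int_\R\frac{1-\cos h}{|h|^\beta}\,dh>0,\qquad\omega(\xi)=a_\beta\,\xi|\xi|^{\beta-1}. \]

\begin{prop}[Equation for the angle]\label{prop-eq}
Let $z$ be a solution. Introduce the time $\tau=\int_0^tL^{-\beta}dt'$ and the function $c=L^\beta\lambda+\mu$. Then
\begin{equation}\label{eq-phi}
\phi_\tau=a_\beta|D|^{\beta-1}\kappa+c\kappa+R,\qquad c_s=S+\frac{L_\tau}L .
\end{equation}
In particular $L_\tau/L=-\hat S(0)$, $\hat c(0)=\hat\mu(0)$, and
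\begin{equation}\label{eq-kappa}
\kappa_\tau=i\omega(D)\kappa+\del_s(c\kappa+R).
\end{equation}
\end{prop}
\begin{proof}
We claim that every front satisfies, in $H^{-1}$,
\begin{equation}\label{zeta-s}
L^\beta\frac{\zeta_s}{z_s}=\mu_s-S+i\big(a_\beta|D|^{\beta-1}\kappa+\mu\kappa+R\big).
\end{equation}
By continuity, Lemma \ref{lem-dense} and scaling, we may assume that $z$ is smooth and $L=1$. Put $J=|z(s+h)-z(s)|^{-\beta}$ and $F=(z_s(s+h)-z_s(s))J$. Then
\[ (\del_s-\del_h)J=\frac{\beta G}{h|h|^\beta},\qquad\frac{(\del_s-\del_h)F}{z_s}=-i\kappa J+(e^{i\Phi(1)}-1)\frac{\beta G}{h|h|^\beta}. \]
At $h=\pm\epsilon$ we have $J=\epsilon^{-\beta}+O(\epsilon^{2-\beta})$ and $F/z_s=\pm i\kappa\epsilon^{1-\beta}+O(\epsilon^{2-\beta})$. Integrating over $\epsilon<h<2\pi-\epsilon$, we find
\begin{equation}\label{zeta-eps}
\frac{\zeta_s}{z_s}=i\kappa\Big(\int_\epsilon^{2\pi-\epsilon}J\,dh+2\epsilon^{1-\beta}\Big)-\int_{|h|>\epsilon}(e^{i\Phi(1)}-1)G\,d\nu+o(1).
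\end{equation}
Next, uniformly in $s$,
\[ \int_\epsilon^{2\pi-\epsilon}J\,dh=\mu+\int_{|h|>\epsilon}\frac{dh}{|h|^\beta}+o(1),\qquad\del_s\int_\epsilon^{2\pi-\epsilon}J\,dh=\int(G-1)\,d\nu+o(1), \]
where we used that $\nu$ is odd. Thus $\mu_s=\int(G-1)d\nu$, which gives the real part of \eqref{zeta-s}. For the imaginary part, use $d\nu=-\chi\,d(|h|^{-\beta})$ and integrate by parts:
\[ \int_{|h|>\epsilon}\Phi(1)\,d\nu=2\epsilon^{1-\beta}\kappa+\int_{|h|>\epsilon}\frac{\kappa(s+h)}{|h|^\beta}\,dh-\mathcal T\kappa+o(1). \]
The divergent terms in \eqref{zeta-eps} cancel, and $\int(\kappa(s)-\kappa(s+h))|h|^{-\beta}dh=a_\beta|D|^{\beta-1}\kappa$. This proves \eqref{zeta-s}.

For a solution, $z_s$ is continuous, does not vanish, and lies in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. Mollification in $s$ therefore justifies the identity
\[ \frac{L_t}L+i\phi_t=\frac{z_{st}}{z_s}=\frac{\zeta_s}{z_s}+\lambda_s+i\lambda\kappa \]
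in $L^\infty H^{-1}$. Multiplying by $L^\beta$ gives \eqref{eq-phi}.
\end{proof}

\subsection{Expansion of the integrands}

An \emph{increment} is a function $\Phi(a)-\Phi(b)$ with $a,b\in[0,1]$; note that $\Phi(0)=0$. Consider a product of $n$ increments and finitely many further factors, where each further factor is either an entire function of an increment, or $H(|A|^2)$ with $H$ holomorphic in the right half-plane. We say that an expression has \emph{order $n$} if it is a finite linear combination of averages of such products over the parameters $a,b,\dots$.

We have $\operatorname{Re}A=\int\cos\Phi(a)\,da$ and $|A|^2=\iint\cos(\Phi(a)-\Phi(b))\,da\,db$. Insert the Taylor formulas for $\cos$ and $\sin$, together with
\[ f^{-1-\beta/2}=1+(1+\tfrac\beta2)(1-f)+(1-f)^2H(f),\qquad f=|A|^2. \]
The result is
\[ G\cos\Phi(1)-1=P_2+P_4,\qquad\Phi(1)-G\sin\Phi(1)=P_3+P_5, \]
where $P_n$ has order $n$, and
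\begin{equation}\label{P23}
\begin{gathered}
P_2=G_2-\tfrac12\Phi(1)^2,\qquad P_3=\tfrac16\Phi(1)^3-\Phi(1)G_2,\\
G_2=\frac{\beta+2}4\int_0^1\!\!\int_0^1(\Phi(a)-\Phi(b))^2da\,db-\frac12\int_0^1\Phi(a)^2da .
\end{gathered}
\end{equation}
In the same way, $|A|^{-\beta}-1$ has order $2$. We split $S=S_2+S_4$ and $R=R_3+R_5$, with
\[ S_n=\int P_n\,d\nu\quad(n=2,4),\qquad R_3=\int P_3\,d\nu,\qquad R_5=\int P_5\,d\nu+\mathcal T\kappa. \]
The Fourier coefficients of $\Phi(a)$ are $e_{ah}(\xi)\hk(\xi)$, where
\begin{equation}\label{e-bound}
e_y(\xi)=\int_0^ye^{i\xi x}dx,\qquad|\del_\xi^je_{ah}(\xi)|\lesssim|h|^j\min(|h|,\br\xi^{-1}),\quad j=0,1,2.
\end{equation}

The next lemma includes an exponential factor, which is needed only in Section \ref{sec-analytic}. For $\rho\ge0$ and $K\ge1$, let $|\xi|_K=\min(|\xi|,K)$, $E(\xi)=e^{\rho|\xi|_K}$, and $|f|_E=\|E\hat f\|_{\ell^1}$. Since $E(\xi+\eta)\le E(\xi)E(\eta)$, this is an algebra norm.

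\begin{lem}[Tame bounds]\label{lem-tame}
For every $M$ there is $\rho_1>0$ such that the following holds. Suppose that $\|E\hk\|_{\ell^2}+\Gamma\le M$ and $\rho\le\rho_1$. Let $\|f\|=\|wE\hat f\|_{\ell^p}$, where $w$ is a weight and $p\in\{1,2\}$, and put $\alpha=\sup_a|\Phi(a)|_E$ and $\Lambda=\sup_a\|\Phi(a)\|$. Then, uniformly in $h$, $\rho$ and $K$,
\[ \|P_n\|\lesssim\alpha^{n-1}(\alpha+\Lambda),\qquad 2\le n\le5. \]
\end{lem}
\begin{proof}
By \eqref{e-bound} and Cauchy--Schwarz, $\alpha\lesssim|h|^{1/2}\lesssim1$. By \eqref{subadd} and Young's inequality,
\begin{equation}\label{product}
\|f_1\cdots f_l\|\le l^{C_w}\sum_j\|f_j\|\prod_{j'\ne j}|f_{j'}|_E.
\end{equation}
It is therefore enough to show that each further factor $F$ obeys $|F|_E\lesssim1$ and $\|F\|\lesssim1+\Lambda$. For an entire function of an increment, this follows by applying \eqref{product} to the power series. In particular it holds for $f=|A|^2$, and the case $w=\br\xi$, $p=2$ gives $\|\br\xi E\hat f\|_{\ell^2}\le C(M)$.

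It remains to treat $H(f)$. We have $\delta\le f\le1$ with $\delta=(3M)^{-2}$. Write $f=f_1+f_2$, where $f_1$ is a partial Fourier sum whose degree depends only on $M$ and is so large that $|f_2|_E\le\delta/8$. There is then $\rho_1=\rho_1(M)>0$ such that $\operatorname{Re}f_1\ge3\delta/4$ and $|f_1|\le2$ for $|\operatorname{Im}s|\le2\rho_1$. On this strip, Cauchy's inequalities give $|H^{(j)}(f_1)|/j!\lesssim(2/\delta)^j$. Hence the Fourier coefficients of $H^{(j)}(f_1)/j!$ are $O((2/\delta)^je^{-2\rho_1|\xi|})$, and both of its norms are $O((2/\delta)^j)$. Applying \eqref{product} to $H(f)=\sum_jH^{(j)}(f_1)f_2^j/j!$ gives $|H(f)|_E\lesssim1$ and $\|H(f)\|\lesssim1+\|f\|$.
\end{proof}

\subsection{Symbols of the leading terms}

By \eqref{P23} and \eqref{e-bound},
\[ \hat S_2(\eta)=i\sum_{\xi_1+\xi_2=\eta}p_2\,\hk(\xi_1)\hk(\xi_2),\qquad\hat R_3(\eta)=\sum_{\xi_1+\xi_2+\xi_3=\eta}p_3\,\hk(\xi_1)\hk(\xi_2)\hk(\xi_3), \]
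where $ip_2$ and $p_3$ are real linear combinations of averages of the functions
\begin{equation}\label{pn}
\int e_{a_1h}(\xi_1)\cdots e_{a_nh}(\xi_n)\,d\nu(h),\qquad\xi\in\R^n,
\end{equation}
with $n=2$ and $n=3$ respectively.

\begin{lem}[Bounds for $p_2$ and $p_3$]\label{lem-p}
The symbol $p_2$ is real and odd, and $p_3$ is real and even. Let $n_1\ge n_2\ge\cdots$ be the numbers $\br{\xi_j}$ in decreasing order. Then, for each $j$,
\[ |p_2|+\br{\xi_j}|\del_jp_2|\lesssim n_1^{\beta-2},\qquad|p_3|\lesssim n_1^{-1}n_2^{\beta-2},\qquad\br{\xi_j}|\del_jp_3|\lesssim n_1^{-1}n_3^{\beta-2}. \]
On a convex set where all $\br{\xi_j}\sim N$, the $C^{\beta-1}$ seminorm of $\nabla p_n$ is $O(N^{-n})$.
\end{lem}
\begin{proof}
The first assertion follows from $\overline{e_y(\xi)}=e_y(-\xi)=-e_{-y}(\xi)$ and the oddness of $\nu$. For the bounds, label the variables so that $\br{\xi_j}=n_j$. We use \eqref{e-bound} and
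\[ \int_0^\infty h^{-\beta}\min(h,n^{-1})\,dh\lesssim n^{\beta-2}. \]
Bounding the factor of lowest frequency in \eqref{pn} by $|h|$ gives the estimates for $|p_n|$. The estimates for $\del_jp_n$ with $j\ge2$ follow from $n_j|\del_\xi e_{a_jh}(\xi_j)|\lesssim|h|$. For $j=1$ we may assume $|\xi_1|\ge1$, since $\nabla p_n$ is bounded. We have $\xi\del_\xi e_{ah}=(h\del_h-1)e_{ah}$. After an integration by parts in $h$, applying $\sum_j\xi_j\del_j$ to \eqref{pn} therefore just replaces $\chi$ by $(\beta-n)\chi-h\chi'$. So $\sum_j\xi_j\del_jp_n$ obeys the same bound as $p_n$, and we can solve for $\xi_1\del_1p_n$. Finally, on the convex set,
\[ |\nabla p_n(\xi)-\nabla p_n(\xi')|\lesssim N^{-n}\int_0^\infty h^{-\beta}\min(1,h|\xi-\xi'|)\,dh\lesssim N^{-n}|\xi-\xi'|^{\beta-1}.\qedhere \]
\end{proof}

\subsection{Summary of bounds}

\begin{prop}\label{prop-bounds}
For a solution with $\M\le M$ and any weight $w$,
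\begin{gather}
w(\eta)|\hat S_2(\eta)|\lesssim\br\eta^{\beta-2}\|\kappa\|_w,\qquad\|w\hat S_4\|_{\ell^1}\lesssim\|\kappa\|_w,\label{S-bound}\\
\|\br D^{2-\beta}R_3\|_w+\|\br DR_5\|_w+\|c\kappa\|_w\lesssim\|\kappa\|_w,\label{R-bound}\\
|L_\tau/L|+L^\beta\|\lambda\|_{L^\infty}+\|\phi_\tau\|_{H^{-1}}\lesssim1.\label{low-bound}
\end{gather}
\end{prop}
\begin{proof}
The bound for $S_2$ follows from Lemma \ref{lem-p}, \eqref{subadd} and Cauchy--Schwarz, because $n_1\gtrsim\br\eta$. For $S_4$ and $R_5$ we use Lemma \ref{lem-tame} with $\rho=0$ and $\alpha\lesssim|h|^{1/2}$. For the norm $\|w\hat f\|_{\ell^1}$ we have $\Lambda\lesssim|h|^{1/2}\|\kappa\|_w$, and for the norm $\|\br\xi w\hat f\|_{\ell^2}$ we have $\Lambda\lesssim\|\kappa\|_w$. In these respective norms $P_4$ and $P_5$ are $O(h^2\|\kappa\|_w)$, and $h^2$ is integrable against $|\nu|$.

For $R_3$, with $\eta=\xi_1+\xi_2+\xi_3$,
\[ \br\eta^{2-\beta}w(\eta)|p_3|\lesssim w(n_1)n_1^{1-\beta}n_2^{\beta-2}\le w(n_1)/n_2. \]
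We apply Minkowski's inequality, and sum over the two lower frequencies by Lemma \ref{lem-kernel}.

Next, $\|\mu\|_{L^\infty}\lesssim1$ and $|\eta\hat c(\eta)|\le|\hat S(\eta)|$. So \eqref{S-bound} gives $\|w\hat c\|_{\ell^1}\lesssim\|\kappa\|_w$, and in particular $\|\hat c\|_{\ell^1}\lesssim1$. The bound for $c\kappa$ follows from \eqref{subadd} and Young's inequality. Lastly, \eqref{low-bound} follows from Proposition \ref{prop-eq} and the case $w=1$.
\end{proof}

\section{Computing the quartic correction}\label{sec-symbol}

Fix a weight $w$, and define
\[ \gamma(\xi)=\xi w(\xi)^2,\qquad\psi(\xi,\xi')=\frac{\gamma(\xi)+\gamma(\xi')}{\xi+\xi'}=\int_0^1\gamma'(u\xi-(1-u)\xi')\,du. \]
With $N=\max(\br\xi,\br{\xi'})$, we have
\begin{equation}\label{psi-bound}
|\nabla^j\psi|\lesssim w(N)^2N^{-j}\quad\text{for }j=0,1,\text{ and also for }j=2\text{ if }\br\xi\sim\br{\xi'}.
\end{equation}
To see this, use the quotient when $|\xi+\xi'|\ge N/2$ and the integral otherwise.

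Let $m(\xi_1,\dots,\xi_4)$ be the average, over all permutations of the variables, of
\[ \tfrac12p_2(\xi_1,\xi_2)\psi(\xi_3,\xi_4)-p_3(\xi_1,\xi_2,\xi_3)\gamma(\xi_4). \]
We work on the hyperplane $\xi_1+\dots+\xi_4=0$, and denote its set of integer points by $\Sigma$. Put
\[ \Omega=\omega(\xi_1)+\dots+\omega(\xi_4),\qquad x_j=\xi_1+\xi_{j+1}\quad(j=1,2,3). \]
The $x_j$ are coordinates on the hyperplane, and $2\xi_1=x_1+x_2+x_3$. The function $m$ is real, symmetric and odd. If some $x_j$ vanishes, then $-\xi$ is a permutation of $\xi$. Therefore
\begin{equation}\label{null}
m=\Omega=0\quad\text{whenever}\quad x_1x_2x_3=0.
\end{equation}
We will see that $\Omega$ has no other zeros. Define $b=m/\Omega$ where $x_1x_2x_3\ne0$, and $b=0$ elsewhere. Then $b$ is real, symmetric and even, and $m=b\Omega$. From now on, $N_1\ge N_2\ge N_3\ge N_4$ are the numbers $\br{\xi_j}$ in decreasing order, and $W=w(N_1)^2$. Note that $N_1\sim N_2$.

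\begin{lem}[Division by $\Omega$]\label{lem-b}
If $\xi\in\Sigma$ and $|\xi_1|\ge|\xi_2|\ge|\xi_3|\ge|\xi_4|$, then
\begin{equation}\label{b1}
(N_1^{\beta-1}+N_3)\,|b|\lesssim w(\xi_1)w(\xi_2)\,k(\xi_3,\xi_4).
\end{equation}
If $\xi_3,\xi_4$ are integers with nonzero sum, and $\xi_1,\xi_2$ are real with $|\xi_1|,|\xi_2|\ge9\max(\br{\xi_3},\br{\xi_4})$, then
\begin{equation}\label{b2}
|b|+N_1|(\del_1-\del_2)b|\lesssim WN_1^{1-\beta}k(\xi_3,\xi_4).
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: the denominator.} By symmetry and evenness, we may assume that $\xi_1\ge|\xi_2|\ge|\xi_3|\ge|\xi_4|$ and $x_1x_2x_3\ne0$. All $x_j$ are then positive. From $\xi_2^2-\xi_3^2=x_3(x_2-x_1)$ and $\xi_3^2-\xi_4^2=x_1(x_3-x_2)$ we obtain
\[ 1\le x_1\le x_2\le x_3\sim N_1,\qquad x_1=|\xi_3+\xi_4|\le2N_3,\qquad N_4\ge N_3-x_1. \]
As $\omega$ is odd,
\[ \Omega=\frac12\int_{-x_1}^{x_1}\Big[\omega'\Big(\frac{x_3+u+x_2}2\Big)-\omega'\Big(\frac{x_3+u-x_2}2\Big)\Big]du. \]
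Here $\omega'(\xi)=\beta a_\beta|\xi|^{\beta-1}$. The integrand is nonnegative because $x_3+u\ge0$, and it is $\gtrsim x_2x_3^{\beta-2}$ for $u\ge0$. Hence
\begin{equation}\label{Omega}
\Omega\gtrsim x_1x_2N_1^{\beta-2}.
\end{equation}

\emph{Step 2: the numerator.} Every pair of the four frequencies has $n_1\ge N_3$, and every triple has $n_1\ge N_2$ and $n_2\ge N_3$. Lemma \ref{lem-p} and \eqref{psi-bound} therefore give, at all real points of the hyperplane,
\begin{equation}\label{m-bound}
|m|\lesssim WN_3^{\beta-2},\qquad\br{\xi_j}|\del_jm|\lesssim WN_4^{\beta-2}.
\end{equation}
By the product rule, they also show that $\nabla m$ has $C^{\beta-1}$ seminorm $O(WN_1^{-2})$ on convex sets where all four frequencies are comparable to $N_1$.

\emph{Step 3: proof of \eqref{b1}.} We claim that
\begin{equation}\label{b0}
|b|\lesssim WN_1^{1-\beta}N_3^{-1}x_1^{\beta-2}.
\end{equation}
Suppose first that $x_2\le x_3/4$. On the rectangle $[0,x_1]\times[0,x_2]\times\{x_3\}$, all $|\xi_j|$ lie between $x_3/4$ and $3x_3/4$. By \eqref{null}, $m$ vanishes where the first coordinate is zero, and $\del m/\del x_1$ vanishes where the second coordinate is zero. The H\"older bound yields $|m|\lesssim WN_1^{-2}x_1x_2^{\beta-1}$. Thus $|b|\lesssim WN_1^{-\beta}x_2^{\beta-2}$ by \eqref{Omega}, which implies \eqref{b0}.

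Suppose next that $x_2>x_3/4$, so that $\Omega\gtrsim x_1N_1^{\beta-1}$. It is enough to show that $|m|\lesssim WN_3^{\beta-3}x_1$, since $N_3^{\beta-2}\lesssim x_1^{\beta-2}$. If $x_1\ge N_3/4$, this is the first part of \eqref{m-bound}. Otherwise $N_4\ge3N_3/4$, and decreasing $x_1$ to zero moves each frequency by at most $N_3/8$. Along this segment $|\nabla m|\lesssim WN_3^{\beta-3}$ by \eqref{m-bound}, and $m=0$ at its end. This proves \eqref{b0}.

Now \eqref{b0} gives $N_1^{\beta-1}|b|\lesssim W/N_3$ and $N_3|b|\lesssim WN_3^{1-\beta}x_1^{\beta-2}$. Both are $O(Wk(\xi_3,\xi_4))$, and $W\sim w(\xi_1)w(\xi_2)$.

\emph{Step 4: proof of \eqref{b2}.} Here $x_2\sim N_1$, so $\Omega\gtrsim x_1N_1^{\beta-1}$. On the other hand, $|(\del_1-\del_2)\Omega|=|\omega'(\xi_1)-\omega'(\xi_2)|\lesssim x_1N_1^{\beta-2}$. By \eqref{m-bound}, the left side of \eqref{b2} is $O(WN_1^{1-\beta}N_4^{\beta-2}x_1^{-1})$. If $x_1\ge N_3/2$, then $N_4^{\beta-2}x_1^{-1}\le2/N_3$. Otherwise $N_4\ge x_1$, and $N_4^{\beta-2}x_1^{-1}\le x_1^{\beta-3}$. In both cases this factor is $O(k(\xi_3,\xi_4))$.
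\end{proof}

We will use \eqref{b1} in the following form. Suppose that $\|\kappa\|_{L^2}+\|f\|_{L^2}\lesssim1$ and $\|f\|_w\lesssim\|\kappa\|_w$. Then
\begin{equation}\label{master}
\sum_\Sigma(N_1^{\beta-1}+N_3)\,\big|b(\xi)\hat f(\xi_1)\hk(\xi_2)\hk(\xi_3)\hk(\xi_4)\big|\lesssim\|\kappa\|_w^2.
\end{equation}
Indeed, split the sum according to the ordering of the frequencies. Fix the two lower ones and apply Cauchy--Schwarz to the two higher ones, which carry the weights. Then sum over the lower ones by Lemma \ref{lem-kernel}. By \eqref{R-bound}, we may take $f$ to be any of $\kappa$, $c\kappa$ and $\br D^{2-\beta}R$.

\section{Modified energy estimate}\label{sec-energy}

Fix an even smooth function $\sigma$, nondecreasing on $[0,\infty)$, with $\sigma=0$ on $[-20,20]$ and $\sigma=1$ outside $(-40,40)$.

\begin{thm}\label{thm-energy}
Let $z$ be a smooth solution with $\M(z)\le M$ for $0\le\tau\le\tau_*$, and let $w$ be a weight. There is $C=C(\beta,M,C_w)$ such that
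\[ \|\kappa(\tau)\|_w\le2e^{C\tau}\|\kappa(0)\|_w,\qquad0\le\tau\le\tau_*. \]
\end{thm}
\begin{proof}
Call a term \emph{acceptable} if it is $O(\|\kappa\|_w^2)$.

\subsection*{The quartic term}
We use \eqref{eq-kappa}. The dispersive term is skew-adjoint, and symmetrising the transport term gives
\[ \frac12\frac d{d\tau}\|\kappa\|_w^2=\frac12\sum_{\xi+\xi'+\eta=0}\psi(\xi,\xi')\widehat{c_s}(\eta)\hk(\xi)\hk(\xi')-i\sum_\xi\gamma(\xi)\hat R(-\xi)\hk(\xi). \]
Since $p_2$ is odd, $\hat S_2(0)=0$, and so $c_s=S_2+S_4-\hat S_4(0)$. By \eqref{psi-bound} and \eqref{subadd},
\[ |\psi(\xi,\xi')|\lesssim w(\xi)w(\xi')+w(\eta)\big(w(\xi)+w(\xi')\big). \]
The contribution of $S_4$ is thus acceptable by \eqref{S-bound}, used with the weights $1$ and $w$. That of $R_5$ is acceptable by \eqref{R-bound}. What remains is exactly
\[ Q=i\sum_\Sigma m(\xi)\hk(\xi_1)\cdots\hk(\xi_4). \]

\subsection*{The correction}
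Define the real number $B=\sum_\Sigma b(\xi)\hk(\xi_1)\cdots\hk(\xi_4)$. Since $b\Omega=m$,
\[ \frac{dB}{d\tau}=Q+4i\sum_\Sigma\xi_1b(\xi)\big(\widehat{c\kappa}+\hat R\big)(\xi_1)\,\hk(\xi_2)\hk(\xi_3)\hk(\xi_4). \]
The term with $R$ is acceptable by \eqref{master}, because $|\xi_1|\le N_1^{\beta-1}\br{\xi_1}^{2-\beta}$. The part of the term with $c\kappa$ in which $|\xi_1|\lesssim N_3$ is acceptable by \eqref{master} as well.

To isolate the rest, let $n=\max(\br{\xi_3},\br{\xi_4})$ and $\sigma_2=\sigma((\xi_1-\xi_2)/n)$. Define $\sigma_3,\sigma_4$ by permuting the indices $2,3,4$. Where $\sigma_2\ne0$ we have $|\xi_1|,|\xi_2|\ge9n$, so at most one $\sigma_j$ is nonzero at any point. If $|\xi_1|\ge50N_3$, then one of them equals $1$. Hence the part of the sum carrying the factor $1-\sigma_2-\sigma_3-\sigma_4$ is acceptable. By symmetry, we need only consider the part carrying $\sigma_2$.

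\subsection*{Cancellation in the transport term}
Fix $\xi_3,\xi_4$ with $x=-\xi_3-\xi_4\ne0$, and write $k_{34}=k(\xi_3,\xi_4)$. For a real variable $\xi$, set
\[ b_*(\xi)=b(\xi,x-\xi,\xi_3,\xi_4)\,\sigma\Big(\frac{2\xi-x}n\Big),\qquad g(\xi)=\xi b_*(\xi). \]
The part in question is $4i\sum_{\xi_3,\xi_4}I\,\hk(\xi_3)\hk(\xi_4)$, where
\[ I=\sum_{\xi+\xi'+\eta=x}g(\xi+\eta)\hat c(\eta)\hk(\xi)\hk(\xi'). \]
As $b_*(x-\xi)=b_*(\xi)$, we have $g(\xi'+\eta)=g(x-\xi)=xb_*(\xi)-g(\xi)$. Symmetrising in $\xi$ and $\xi'$, we get $2I=I_1+I_2$, with
\begin{align*}
I_1&=x\sum_\xi b_*(\xi)\hk(\xi)\widehat{c\kappa}(x-\xi),\\
I_2&=\sum_{\xi+\xi'+\eta=x}\big(g(\xi+\eta)-g(\xi)\big)\hat c(\eta)\hk(\xi)\hk(\xi').
\end{align*}
Since $|x|\le2N_3$ on the support of $b_*$, the contribution of $I_1$ is acceptable by \eqref{master}.

For $I_2$, \eqref{b2} gives $|g'(\xi)|\lesssim k_{34}w(\xi)^2\br\xi^{1-\beta}$. Here we used that $|\xi|\lesssim n$ when the derivative falls on $\sigma$. Let $N=\max(\br\xi,\br{\xi+\eta})$. Because $1-\beta>-1$, integration yields
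\[ |g(\xi+\eta)-g(\xi)|\lesssim k_{34}\,w(N)^2\,|\eta|N^{1-\beta}. \]
The left side vanishes unless $\max(|\xi|,|\xi+\eta|)\ge9n\ge4|x|$. In that case at least two of $|\xi|,|\xi'|,|\eta|$ are $\gtrsim N$, so
\[ w(N)^2\lesssim w(\xi)w(\xi')+w(\eta)\big(w(\xi)+w(\xi')\big). \]
By \eqref{S-bound},
\[ w(\eta)|\eta\hat c(\eta)|N^{1-\beta}\lesssim\|\kappa\|_w\,k(-\xi,\xi+\eta)+w(\eta)|\hat S_4(\eta)|. \]
View the right side as a kernel in the variables $\xi$ and $\xi+\eta=x-\xi'$. By Lemma \ref{lem-kernel} and Young's inequality, its norm on $\ell^2$ is $O(\|\kappa\|_w)$. For the weight $1$, the corresponding norm is $O(1)$. It follows that $|I_2|\lesssim k_{34}\|\kappa\|_w^2$. A second application of Lemma \ref{lem-kernel}, now in $\xi_3$ and $\xi_4$, shows that the contribution of $I_2$ is acceptable.

\subsection*{Coercivity}
We have shown that the derivative of $\frac12\|\kappa\|_w^2-B$ is acceptable. Split $B=B_{\rm low}+B_{\rm high}$, according to whether $N_1\le N_0$ or $N_1>N_0$. By \eqref{master}, $|B_{\rm high}|\lesssim N_0^{1-\beta}\|\kappa\|_w^2$. Choose $N_0=N_0(\beta,M,C_w)$ so large that $\mathcal E=\frac12\|\kappa\|_w^2-B_{\rm high}$ satisfies
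\[ \tfrac14\|\kappa\|_w^2\le\mathcal E\le\|\kappa\|_w^2. \]
The sum $B_{\rm low}$ is finite, and $|\del_\tau\hk(\xi)|\lesssim\br\xi^2$ by \eqref{low-bound}. Its derivative is therefore $O(1)$, which is acceptable since $\|\kappa\|_w\ge1$. Thus $|\mathcal E'|\lesssim\mathcal E$, and Gr\"onwall's inequality finishes the proof.
\end{proof}

\section{Propagating analyticity}\label{sec-analytic}

\begin{prop}\label{prop-analytic}
Let $z$ be a smooth solution on $[0,T]$ with analytic initial data. Then $\sup_{[0,T]}\|\br\xi^2e^{\rho|\xi|}\hk\|_{\ell^2}<\infty$ for some $\rho>0$.
\end{prop}
\begin{proof}
Let $M=1+\sup_{[0,T]}(\|\kappa\|_{H^1}+\Gamma)$, and take $\rho_1$ from Lemma \ref{lem-tame}. For a function $\rho(\tau)\in(0,\rho_1]$ to be chosen, put $E=e^{\rho|\xi|_K}$, $V=\br\xi^2E$, and
\[ X=\|V\hk\|_{\ell^2},\qquad Y=\||\xi|_K^{1/2}V\hk\|_{\ell^2}. \]
Both are finite, since $E$ is bounded. All constants below are independent of $K$ and $\rho$.

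We work on an interval on which $\rho X\le1$. The inequality $E\le1+\rho|\xi|E$ then gives $\|\br\xi E\hk\|_{\ell^2}+\Gamma\le M$. In particular $|\kappa|_E\lesssim1$, and Lemma \ref{lem-tame} applies with $\alpha\lesssim|h|$. For $(w,p)=(1,1)$, $(\br\xi^2,2)$ and $(\br\xi^3,2)$, the quantity $\Lambda$ is $O(|h|)$, $O(|h|X)$ and $O(X)$ respectively. Consequently,
\begin{equation}\label{an-bounds}
|c_s|_E\lesssim1,\qquad\|V\widehat{c_s}\|_{\ell^2}+\|V\widehat{R_s}\|_{\ell^2}\lesssim X.
\end{equation}
By \eqref{eq-kappa},
\[ \frac12\frac{d}{d\tau}X^2=\rho'Y^2-i\sum_{\xi+\xi'+\eta=0}\xi'V(\xi')^2\hat c(\eta)\hk(\xi)\hk(\xi')+O(X^2). \]
If $V(\xi')^2$ is replaced by $V(\xi)V(\xi')$, then symmetrisation turns the factor $\xi'$ into $-\eta/2$, and the sum is $O(X^2)$. To bound the error in this replacement, we use
\[ |\xi'|\,|V(\xi')-V(\xi)|\lesssim\begin{cases}|\eta|E(\eta)V(\xi)\big(1+\rho|\xi|_K^{1/2}|\xi'|_K^{1/2}\big),&|\eta|\le|\xi|/2,\\[2pt]|\eta|V(\eta)E(\xi),&|\eta|>|\xi|/2.\end{cases} \]
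The second line holds because $|\xi|,|\xi'|\le3|\eta|$ there. The first follows from the mean value theorem, once we note that $E(\xi)=E(\xi')$ unless $\min(|\xi|,|\xi'|)<K$, in which case $|\xi'|\sim|\xi|_K\sim|\xi'|_K$. Young's inequality and \eqref{an-bounds} now give
\[ \frac12\frac d{d\tau}X^2\le(\rho'+C\rho)Y^2+CX^2,\qquad C=C(\beta,M). \]

Choose $\rho=\rho_0e^{-C\tau}$, with $\rho_0\le\rho_1$ so small that $\rho_0\|\br\xi^2e^{\rho_0|\xi|}\hk\|_{\ell^2}\le\frac12$ at the initial time. Then $X(\tau)\le e^{C\tau}X(0)$, and hence $\rho X\le\frac12$. By continuity these bounds hold throughout $[0,T]$. It remains to let $K\to\infty$.
\end{proof}

\section{Comparing two solutions}\label{sec-unique}

As in \cite{CS}, we compare the tangents in $L^2$. The controlling norm is the one in the continuation criterion of \cite{GP}.

\begin{prop}[Uniqueness]\label{prop-unique}
Let $z,\tilde z$ be solutions on $[0,T]$ with the same data. If $\kappa,\tilde\kappa\in L^2(0,T;L^q)$ for some finite $q>2/(2-\beta)$, then $z=\tilde z$.
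\end{prop}
\begin{proof}
Let $M$ bound $\M(z)$ and $\M(\tilde z)$. We express each solution in its own time $\tau$, and work on the common interval. The periodic function $v=\phi-\tilde\phi$ vanishes initially, lies in $L^\infty H^1\cap W^{1,\infty}H^{-1}$, and satisfies
\[ v_\tau=i\omega(D)v+cv_s+(c-\tilde c)\tilde\kappa+R-\tilde R. \]
Put $\Xi=1+\|\kappa\|_{L^q}+\|\tilde\kappa\|_{L^q}$ and $1/p=1/2-1/q$. We will show that
\begin{equation}\label{diff}
\|c_s\|_{L^\infty}\lesssim\Xi^2,\qquad\|R-\tilde R\|_{L^2}\lesssim\Xi^2\|v\|_{L^2},\qquad\|c-\tilde c\|_{L^p}\lesssim\Xi\|v\|_{L^2}.
\end{equation}

The increments of both solutions are bounded by $U_h(s)=\int_{-|h|}^{|h|}(|\kappa|+|\tilde\kappa|)(s+y)\,dy$, and
\[ \|U_h\|_{L^2}\lesssim|h|,\qquad\|U_h\|_{L^\infty}\lesssim\min(|h|^{1/2},\Xi|h|^{1-1/q}). \]
Corresponding increments differ by at most $2\|v\|_{L^2}$ in $L^2$. Subtracting factor by factor, we see that every expression $P$ of order $n$ obeys
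\begin{equation}\label{P-diff}
|P|\lesssim U_h^n,\qquad|P-\tilde P|\lesssim U_h^{n-1}v_h,
\end{equation}
for some function $v_h$ with $\|v_h\|_{L^2}\le\|v\|_{L^2}$. Since $2-2/q>\beta$, integration against $|\nu|$ proves the first two estimates in \eqref{diff}; the term $\mathcal Tv_s$ is $O(\|v\|_{L^2})$. Since $\|U_h^3\|_{L^2}\lesssim h^2$ and $\|U_h\|_{L^2}\lesssim|h|$, \eqref{P-diff} also gives
\begin{equation}\label{S4-diff}
\|S_4-\tilde S_4\|_{L^1}+\|\mu-\tilde\mu\|_{L^1}\lesssim\|v\|_{L^2}.
\end{equation}

For $S_2$ we need an explicit primitive. By \eqref{P23}, $P_2$ is a combination of averages of the squares $F_h(s)=(\phi(s+ah)-\phi(s+bh))^2$. These satisfy $F_{-h}(s)=F_h(s-(a+b)h)$. As $\nu$ is odd,
\[ \int F_h\,d\nu=\del_s\int_{h>0}\int_{-(a+b)h}^0F_h(s+y)\,dy\,d\nu(h). \]
Thus $S_2=\del_sc_2$, for a periodic function $c_2$ such that
\[ |c_2-\tilde c_2|(s)\lesssim\int_0^{2\pi}\frac{\|U_h\|_{L^\infty}}{h^{1+\beta}}\int_{-h}^h|v(s+y)|\,dy\,dh. \]
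By Young's inequality, the inner integral has $L^p$ norm $O(h^{1-1/q}\|v\|_{L^2})$. Hence $\|c_2-\tilde c_2\|_{L^p}\lesssim\Xi\|v\|_{L^2}$. Now $(c-c_2)_s=S_4-\hat S_4(0)$ and $\hat c(0)=\hat\mu(0)$, so \eqref{S4-diff} completes the proof of \eqref{diff}.

Pairing the equation with $v$ gives $\frac d{d\tau}\|v\|_{L^2}^2\lesssim\Xi^2\|v\|_{L^2}^2$, and so $v=0$. By Proposition \ref{prop-eq}, the two solutions have the same $L$ and $\lambda$ as functions of $\tau$. In particular their changes of time agree. Therefore $z_s=\tilde z_s$, and then $z_t=\tilde z_t$ by \eqref{CDE}.
\end{proof}

Sobolev embedding would verify the hypothesis of Proposition \ref{prop-unique} only for $r>(3+\beta)/2$. Dispersion lowers this threshold, by the argument of \cite{BGT,KTz}.

\begin{lem}[Strichartz estimate]\label{lem-strichartz}
If $r>r_\beta$, then every solution in $L^\infty(0,T;H^r)$ has $\kappa\in L^4(0,T;L^q)$, for some finite $q=q(r,\beta)>2/(2-\beta)$.
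\end{lem}
\begin{proof}
For dyadic $N\ge1$, let $\Pi_N$ be the projection onto $N\le|\xi|<2N$. Van der Corput's estimate \cite[Theorem 2.2]{GK} says that if $f$ is real and $C^2$, with $|f''|\sim d$ on an interval of length $N$, then the sum of $e^{if}$ over the integers in that interval is $O(Nd^{1/2}+d^{-1/2})$. Take $f(\xi)=s\xi+\tau\omega(\xi)$ and $d=|\tau|N^{\beta-2}$. For $|\tau|\le1/N$ we have $Nd\le1$, so
\[ \|e^{i\tau\omega(D)}\Pi_N\|_{L^1\to L^\infty}\lesssim N^{(2-\beta)/2}|\tau|^{-1/2}. \]
The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality then give
\[ \|e^{i\tau\omega(D)}\Pi_Nf\|_{L^4(I;L^\infty)}\lesssim N^{(2-\beta)/4}\|f\|_{L^2}\qquad\text{if }|I|\le1/N. \]
In the rest of the proof, constants may depend on the solution. By \eqref{R-bound}, both $\kappa$ and $c\kappa+R$ are bounded in $H^{r-2}$. In Duhamel's formula for \eqref{eq-kappa} on $I$, the length of $I$ compensates for the derivative. Hence $\|\Pi_N\kappa\|_{L^4(I;L^\infty)}\lesssim N^{(2-\beta)/4+2-r}$. We sum the fourth powers over $O(N)$ intervals, and interpolate with $\|\Pi_N\kappa\|_{L^2}\lesssim N^{2-r}$, to obtain
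\[ \|\Pi_N\kappa\|_{L^4L^q}\lesssim N^{\frac{3-\beta}4(1-\frac2q)+2-r}. \]
As $q\downarrow2/(2-\beta)$, the exponent tends to $\frac14(3-\beta)(\beta-1)+2-r=r_\beta-r<0$. For $q$ close to this value we can therefore sum over $N$.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-analytic}]
Let $z_0$ be a smooth front with $\M(z_0)<M$, and let $z$ be the solution from Theorem \ref{thm-GP}. It is unique by Proposition \ref{prop-unique}. Consider times $\tau\le1$ up to which it exists and satisfies $\M\le4M$. By Theorem \ref{thm-energy} with $w=1$,
\[ \|\kappa(\tau)\|_{L^2}\le2e^{C\tau}\|\kappa(0)\|_{L^2}. \]
By \eqref{low-bound} and the inequality $\|f\|_{L^\infty}\lesssim\|f\|_{H^{-1}}^{1/4}\|f\|_{H^1}^{3/4}$,
\[ |\log(L/L_0)|\lesssim\tau,\qquad\|\phi(\tau)-\phi(0)\|_{L^\infty}\lesssim\tau^{1/4}. \]
In view of \eqref{gamma-cts}, there is $\tau_1=\tau_1(\beta,M)\in(0,1]$ such that $\M\le3M$ and $\frac12\le(L/L_0)^\beta\le2$ at all such times $\tau\le\tau_1$. By continuity, these bounds hold for as long as the solution exists and $\tau\le\tau_1$. On the same interval, $z_t$ is bounded in $L^2$ by \eqref{low-bound}, and $\kappa$ is bounded in $H^1$ by Theorem \ref{thm-energy} with $w=\br\xi$. So $z$ is bounded in $H^3$, and Theorem \ref{thm-GP} shows that the solution continues beyond $\tau=\tau_1$. With $\tau_0=\tau_1/4$, we conclude that
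\begin{equation}\label{lifespan}
T^*>2\tau_0L_0^\beta,\qquad\text{and}\qquad\M\le3M,\quad\tau\le\tau_1\quad\text{for }0\le t\le2\tau_0L_0^\beta.
\end{equation}
This proves (i). Part (ii) follows from Proposition \ref{prop-analytic}, since $z_s=Le^{i\phi}$ and $\phi_s=\kappa$.

For (iii), note that the signed area enclosed by the curve has derivative
\[ \int_\T z_t\times z_s\,ds=-\iint_{\T^2}\frac{z_s(s')\times z_s(s)}{|z(s')-z(s)|^\beta}\,ds'\,ds=0, \]
by antisymmetry. The isoperimetric inequality thus bounds $L$ from below on $[0,T^*)$. Suppose that $T^*<\infty$ and that $\M$ is bounded along a sequence $t_n\uparrow T^*$. Applying (i) at time $t_n$, for large $n$, continues the solution smoothly past $T^*$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rough}]
Take any smooth fronts $z_0^n\to z_0$ in $H^r$; they exist by Lemma \ref{lem-dense}. As in \cite{KTz}, we measure their curvatures in a slightly stronger norm. Choose $K_1\ge1$ and $K_{j+1}\ge2K_j$ so that, for every $n$, the part of $\kappa_0^n$ at frequencies above $K_j$ has $H^{r-2}$ norm at most $2^{-j}$. Then
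\[ w(\xi)=\br\xi^{r-2}\Big(1+\sum_{j\ge1}\sigma(\xi/K_j)\Big) \]
is a weight, $w(\xi)/\br\xi^{r-2}\to\infty$ as $|\xi|\to\infty$, and $\sup_n\|\kappa_0^n\|_w<\infty$.

Let $T'<2\tau_0L_0^\beta$. By \eqref{lifespan}, for large $n$ the smooth solutions $z^n$ exist on $[0,T']$, with $\M\le3M$ and with $L$ comparable to $L_0$. Theorem \ref{thm-energy} bounds $\|\kappa^n\|_w$ uniformly, and \eqref{low-bound} bounds $\|\lambda^n\|_{L^\infty}$ and $\|z^n_t\|_{L^2}$ uniformly. The $z^n$ therefore take values in a compact subset of $H^r$, and are uniformly Lipschitz into $L^2$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T'];H^r)$, and its limit $z$ is a front at each time. Along a further subsequence, $\lambda^n$ converges weakly-$*$ in $L^\infty$ to a function of mean zero in $s$. Since $\zeta^n\to\zeta$ in $C([0,T'];L^2)$, the limit solves \eqref{CDE}. The choice $T'=T$ proves existence.

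Now let $r>r_\beta$. Uniqueness follows from Lemma \ref{lem-strichartz} and Proposition \ref{prop-unique}. It implies that the whole sequence $z^n$ converges to $z$, whichever smooth approximation of $z_0$ was chosen. Finally, let $y_0^n$ be arbitrary fronts converging to $z_0$ in $H^r$. Because $T<2\tau_0L_0^\beta$, the argument above gives solutions $y^n$ on $[0,T]$ for large $n$, and each is within $1/n$ of a smooth solution in $C([0,T];H^r)$. The data of these smooth solutions converge to $z_0$, so the smooth solutions converge to $z$. Hence $y^n\to z$ in $C([0,T];H^r)$.
\end{proof}

\end{document}
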